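# Bases and universal spaces for superreflexive Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every separable superreflexive Banach space embeds isometrically into a superreflexive space with a Schauder basis, with no loss in the power types of convexity and smoothness. We also prove that all separable spaces with a prescribed modulus of convexity embed isometrically into a single uniformly convex space with a basis.

## 1. Introduction

Zippin [Z] proved that every separable reflexive space embeds into a reflexive space with a basis. We answer two questions about the superreflexive case which, to our knowledge, have remained open.

1. Does every separable superreflexive space embed into a *superreflexive* space with a basis?
2. Which classes of separable spaces have a separable *superreflexive*, or uniformly convex, universal space?

**Previous results.** Building on Prus [Pr], Odell and Schlumprecht [OS] embedded every separable superreflexive space into a reflexive space with a finite-dimensional decomposition (FDD) satisfying upper and lower $\ell_p$-estimates. They obtained a separable reflexive space containing all separable superreflexive spaces; see also [DF]. Schlumprecht [S] proved Zippin's theorem with control of Szlenk indices. Kurka [K2] obtained isometric versions of Zippin's theorem and of the reflexive universal space. None of these results gives a superreflexive ambient space.

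A preprint of Tokarev [T] asserts the existence of superreflexive isomorphically universal spaces, without bases. Its amalgamation step treats the canonical maps into an $\ell_2$ push-out as isometries, whereas they shrink the common subspace by the factor $\sqrt2$. We do not use it.

**New results.** Call a space *$p$-smoothable* (*$q$-convexifiable*) if it has an equivalent norm whose modulus of smoothness (convexity) has power type $p$ (respectively $q$). Throughout, spaces are real, $1<p\le2\le q<\infty$, and $\delta_X$ is the modulus of convexity of $X$.

**Theorem A.** *Let $X$ be separable, infinite-dimensional and superreflexive, and choose $p$ so that $X$ is $p$-smoothable. Then $X$ embeds isometrically into a space $Y$ which has a Schauder basis and is isomorphic to a quotient of $\ell_p(X)$.*

*In particular, $Y$ is superreflexive and $p$-smoothable, it is $q$-convexifiable if $X$ is, and it is UMD if $X$ is. If the norm of $X$ is uniformly convex (of power type $q$), the norm of $Y$ can be chosen likewise.*

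**Theorem B.** *Let $\mathcal C$ be a class of separable spaces that are $p$-smoothable and $q$-convexifiable with a common constant. There is a space $U$ with a Schauder basis such that:*

1. *$U$ contains an isometric copy of every member of $\mathcal C$.*
2. *$U$ is $r$-smoothable for all $1<r<p$ and $r$-convexifiable for all $r>q$.*
3. *If $\inf_{X\in\mathcal C}\delta_X(t)>0$ for all $t>0$, then $U$ can be chosen uniformly convex. If this infimum is at least $ct^q$ and $r>q$ is given, then $\delta_U$ can be chosen of power type $r$.*

**Corollary C.** *A set $\mathcal C$ of separable Banach spaces has*

1. *a separable uniformly convex isometrically universal space if and only if $\inf_{X\in\mathcal C}\delta_X(t)>0$ for all $t>0$;*
2. *a separable superreflexive isometrically universal space if and only if $(\sum_{X\in\mathcal C}X)_{\ell_2}$ is superreflexive;*
3. *a separable superreflexive isomorphically universal space if and only if its members can be renormed to satisfy the condition in 1.*

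*In each case the universal space can be chosen to have a basis.*

We do not know whether the arbitrarily small loss of exponents in Theorem B is necessary.

**Method.** We follow the scheme by which Dodos [Do] characterized the classes that embed into a single non-universal space. He enlarges every member of the class, uniformly, to a space with a basis, using the $\ell_1$ push-outs of Kislyakov and Bourgain–Pisier. He then amalgamates the enlarged spaces along a tree by the $\ell_2$ Baire sum of [AD].

Both steps destroy superreflexivity. We replace the first by a single $\ell_p$ push-out, written in dual form in §3. We replace the second by a self-dual tree norm, whose martingales we estimate through the Baire sum in §5.

## 2. Conventions

A norm is *$p$-smooth*, respectively *$q$-convex*, with constant $K$ if
$$\tfrac12(\|x+y\|^p+\|x-y\|^p)\le\|x\|^p+K^p\|y\|^p,$$
respectively
$$\tfrac12(\|x+y\|^q+\|x-y\|^q)\ge\|x\|^q+K^{-q}\|y\|^q .$$
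A space is $p$-smoothable ($q$-convexifiable) *with constant $K$* if it has a $K$-equivalent norm of this kind. We use the following standard facts. The first two hold with control of constants.

* **(F1)** These inequalities are equivalent to the corresponding power types of the moduli. They pass to subspaces and quotients. A norm is $p$-smooth if and only if its dual is $p'$-convex [BCL].
* **(F2)** $p$-smoothness passes to $\ell_s$-sums and to $L_s(X)$ for $p\le s<\infty$. So does $q$-convexity for $1<s\le q$ [F].
* **(F3)** Superreflexivity is equivalent to each of the following: having an equivalent uniformly convex norm, being $p$-smoothable for some $p$, being $q$-convexifiable for some $q$ [E, Pi]. An $\ell_2$-sum of spaces with a common modulus of convexity is uniformly convex [Da].

The constants $c,C>0$, and those implicit in $\lesssim$, depend only on the exponents and constants in the hypotheses. An FDD may have zero summands.

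Let $\varepsilon_1,\varepsilon_2,\dots$ be independent random signs. A finite sequence $(h_k)$ is *predictable* if $h_k$ is a function of $\varepsilon_1,\dots,\varepsilon_{k-1}$. If $X$ is $p$-smoothable, iterating the smoothness inequality in $L_2(X)$ gives
$$\Big\|\sum_k\varepsilon_kh_k\Big\|_{L_2(X)}\lesssim\Big(\sum_k\|h_k\|_{L_2(X)}^p\Big)^{1/p}.\tag{1}$$

## 3. Embedding into a space with an FDD

Put $\tau_n=2^{-n-3}$. Overlapping finite-dimensional blocks of $X^*$, which we use below, also appear in [S]. Property (c) is needed only for Theorem B.

**Proposition 1.** *Let $X$ be separable and $p$-smoothable with constant $K$, and let $\beta>1$. There are a quotient $Y$ of $\ell_p(X)$ with an FDD with partial sum projections $P_n$, a contraction $i:X\to Y$, finite-dimensional subspaces $E_1\subset E_2\subset\dots$ of $X$, and functionals $f_v\in Y^*$ for $v\in B_{X^*}$, such that*

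* *(a) $\|P_n\|\le C$, and $P_nie=ie$ for $e\in E_n$;*
* *(b) $\|f_v\|\le C$ and $i^*f_v=v$, so that $i$ is an isomorphic embedding;*
* *(c) $\|i^*P_n^*f_v\|\le1+2\tau_n-c\,(1-\|v|_{E_n}\|)^\beta$.*

*Proof.* Let $V=X^*$, $s=p'$ and $\alpha=1-1/\beta$. Let $|\cdot|$ be an equivalent $s$-convex norm on $V$. On the ball $(1+\tau_n)B_V$ of the original norm, define
$$\Phi_n(u)=|u|^s-(1+\tau_n-\|u\|)^\alpha .$$
The subtracted term is concave, so
$$\tfrac12\big(\Phi_n(u)+\Phi_n(u')\big)-\Phi_n\big(\tfrac{u+u'}2\big)\ge c\|u-u'\|^s.\tag{2}$$

*Choice of subspaces.* We choose increasing finite-dimensional subspaces $E_n\subset X$ and $F_n\subset V$, starting from $E_0=\{0\}$ and $F_0=\{0\}$. Choose $E_n\supset E_{n-1}$ to contain the $n$th term of a fixed dense sequence and to satisfy $\|y\|\le2\|y|_{E_n}\|$ for all $y\in F_{n-1}$.

For $\varphi\in(1+\tau_n)B_{E_n^*}$, let $m_n(\varphi)$ be the minimum of $\Phi_n$ over the extensions of $\varphi$ in its domain. By reflexivity and (2), it is attained at a unique point $u_n(\varphi)$. The function $m_n$ is convex and finite, hence continuous on the smaller ball $B_{E_n^*}$. By (2),
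$$c\|u_n(\varphi)-u_n(\psi)\|^s\le\tfrac12\big(m_n(\varphi)+m_n(\psi)\big)-m_n\big(\tfrac{\varphi+\psi}2\big).$$
So $u_n$ is continuous on $B_{E_n^*}$, and $u_n(B_{E_n^*})$ is norm compact.

Let $F_n\supset F_{n-1}$ contain the range of a linear right inverse of the restriction map $V\to E_n^*$, and a sufficiently fine finite net of this compact set. Correcting net points by the right inverse, we see that every $\varphi\in B_{E_n^*}$ has an extension $y_n(\varphi)\in F_n$ with $\|y_n(\varphi)-u_n(\varphi)\|\le\tau_n$.

*The space.* Put $G_n=F_n\cap E_{n-1}^\perp$. Let $W$ be the closure in $V\oplus_s\ell_s(V)$ of the vectors
$$\Big(\sum_kd_k,\ (d_k)_k\Big),\qquad d_k\in G_k,\quad d_k=0\text{ for large }k.$$
The space $E_{n+1}$ is $2$-norming for $F_n$ and is annihilated by $d_k$ for $k\ge n+2$. Hence
$$\Big\|\sum_{k\le n}d_k\Big\|\le2\Big\|\sum_kd_k\Big\|+2\|d_{n+1}\| .$$
So $(G_n)$ is an FDD of $W$ with an absolute constant.

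Let $Y=W^*$. By reflexivity, $Y$ is a quotient of $\ell_p(X)$ and carries the dual FDD. Let $i$ be the adjoint of the first coordinate map $W\to V$. Since $d_k$ vanishes on $E_n$ for $k>n$, (a) holds.

*Lifting.* Fix $v\in B_V$, and write $u_n,y_n,m_n$ for the values at $v|_{E_n}$. For $k>n$, the point $u_k$ competes in the minimization defining $u_n$, and $\Phi_n(u_k)\le\Phi_k(u_k)$. Thus (2) gives
$$2c\|u_k-u_n\|^s\le m_k-m_n .$$
So $(m_n)$ is increasing, and it is uniformly bounded. Therefore $(u_n)$ converges, necessarily to $v$, and $\sum_n\|u_{n+1}-u_n\|^s\le C$.

With $y_0=0$ we have $y_n-y_{n-1}\in G_n$ and $y_n\to v$. Hence
$$f_v=\big(v,(y_n-y_{n-1})_n\big)$$
belongs to $W=Y^*$ and satisfies (b). Moreover $i^*P_n^*f_v=y_n$.

*Proof of (c).* Put $a=\|v|_{E_n}\|$ and $\gamma=1+\tau_n-\|u_n\|$. Let $v_0$ extend $v|_{E_n}$ with norm $a$. Comparing $u_n$ with $(1-\theta)u_n+\theta v_0$ gives
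$$\gamma^\alpha\ge\theta^\alpha(1-a)^\alpha-L\theta\qquad(0\le\theta\le1),$$
where $L\ge1$ depends only on the Lipschitz constant of $|\cdot|^s$ on $2B_V$. Take $\theta=((1-a)^\alpha/(2L))^\beta$. The right side then equals $L\theta$, so $\gamma\ge c(1-a)^\beta$. Finally, $\|y_n\|\le1+2\tau_n-\gamma$. ∎

## 4. Bases, renorming, and Theorem A

The next proof combines Pełczyński's repeated rank-one decomposition of the identity [Pe] with a dyadic Besov norm of negative order.

**Lemma 2.** *Let $1<s<\infty$, and let $W$ be infinite-dimensional with an FDD. There is a subspace $N$ of $\ell_s(W)$ such that $W\oplus_sN$ has a basis.*

*Proof.* Let $G\ne\{0\}$ be finite-dimensional and put $\theta=1/(2s')$. Let $\mathbb E_k$ be averaging over dyadic intervals of length $2^{-k}$. For dyadic step functions $f:[0,1)\to G$, set
$$\|f\|_*=\Big(\sum_{k\ge0}2^{-k\theta s}\|\mathbb E_kf\|_{L_s(G)}^s\Big)^{1/s}.$$
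This normed space embeds isometrically into $\ell_s(G)$.

Let $t<1$ be dyadic and put $t_k=2^{-k}\lfloor2^kt\rfloor$. The interval $[t_k,t)$ is a disjoint union of dyadic intervals, at most one of each length $2^{-j}$ with $j>k$. The integral of $f$ over such an interval has norm at most $2^{-j/s'}\|\mathbb E_jf\|_{L_s}$. Therefore
$$\|\mathbb E_k(1_{[0,t)}f)\|_{L_s}\le\|\mathbb E_kf\|_{L_s}+2^{k/s'}\Big\|\int_{t_k}^tf\Big\|\le\sum_{j\ge k}2^{(k-j)/s'}\|\mathbb E_jf\|_{L_s}.$$
Since $\theta<1/s'$, Young's convolution inequality gives
$$\|1_{[0,t)}f\|_*\le C_s\|f\|_*.\tag{3}$$

Write the identity of $G$ as $x=\sum_{l=1}^de_l^*(x)e_l$, with $d=2^\nu$ and all $e_l\neq0$; some $e_l^*$ may be zero. Extend both sequences $d$-periodically. For $m\ge\nu$, let $I_1,\dots,I_{2^m}$ be the dyadic intervals of length $2^{-m}$, in order. By (3), the functions $e_l1_{I_l}$ form a basis of their span $H$, with constant at most $C_s$.

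Define $Q:H\to G$ and $R:G\to H$ by
$$Qf=\int_0^1 f,\qquad Rx=d\sum_le_l^*(x)e_l1_{I_l}.$$
Then $\|Q\|\le1$, and $\mathbb E_kRx=x$ for $k\le m-\nu$. In particular $QR$ is the identity. Also $\|Rx\|_{L_\infty}\le c_G\|x\|$, with $c_G$ independent of $m$. For large $m$ it follows that $\|R\|\le C_s$. Hence $H$ is isomorphic to $G\oplus_s\ker Q$, with a constant depending only on $s$.

Apply this to each nonzero summand $G_n$ of $W$, and let $N=(\sum_n\ker Q_n)_{\ell_s}$. The spaces $G_n\oplus_s\ker Q_n$ form an FDD of $W\oplus_sN$, and they have bases with uniformly bounded constants. Concatenating these bases gives a basis. ∎

**Lemma 3.** *Let $\Sigma\neq\emptyset$ be a bounded symmetric subset of a Banach space $U$. Let $(F_u)_{u\in\Sigma}$ be bounded in $U^*$, with $F_u(u)=1$ and $F_u(u')\le1$ for $u,u'\in\Sigma$. Then $\Sigma$ lies in the unit sphere of an equivalent norm. This norm can be chosen*

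* *uniformly convex, if $U$ is superreflexive and $\|u-u'\|\to0$ uniformly as $F_u(u')\to1$;*
* *$r$-convex, if $U$ is $r$-convexifiable and $F_u(u')\le1-c\|u-u'\|^r$.*

*Proof.* For the first claim, take $\max(\kappa\|z\|,\sup_u|F_u(z)|)$ with $\kappa>0$ small.

For the second, let $|\cdot|$ be an equivalent uniformly convex norm, and let $D$ be the diameter of $\Sigma$ in it. Put
$$\omega(t)=\min\big(\tfrac12,\ \inf\{1-F_u(u'):|u-u'|\ge t\}\big),\qquad\phi(t)=\Big(\frac1D\int_0^t\sqrt{\omega}\Big)^2 .$$
Then $\phi$ is strictly increasing, strictly convex and superlinear, and $\phi\le\omega$ on $[0,D]$.

The function $\phi(|\cdot|)$ is uniformly convex on bounded sets. Indeed, suppose its midpoint defect tends to zero along bounded sequences $x_n,y_n$. Along a subsequence, $|x_n|$, $|y_n|$ and $|x_n+y_n|/2$ converge. Strict convexity and monotonicity force the three limits to agree, so $|x_n-y_n|\to0$ along it.

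Define
$$\Psi(z)=\sup_{u\in\Sigma,\ \sigma=\pm1}\big[F_u(\sigma z)+\phi(|\sigma z-u|)\big].$$
This function is even and coercive. On bounded sets it is Lipschitz and uniformly convex. Also $\Psi=1$ on $\Sigma$ and $\Psi(0)\le\frac12$. So $\{\Psi\le1\}$ is the unit ball of an equivalent norm whose sphere contains $\Sigma$. If $\Psi(z)\le1-\gamma$, this unit ball contains a ball about $z$ of radius proportional to $\gamma$. Hence the norm is uniformly convex.

For the third claim, use the same $\Psi$ with an $r$-convex norm $|\cdot|$ and $\phi(t)=\kappa t^r$, where $\kappa$ is small. ∎

**Proof of Theorem A.** Take $Y$ from Proposition 1, and apply Lemma 2 to $Y^*\subset\ell_{p'}(X^*)$ with $s=p'$. The space $Y^*\oplus_{p'}N$ has a basis and embeds into $\ell_{p'}(X^*)$. By reflexivity, its dual $Y\oplus_pN^*$ has a basis and is a quotient of $\ell_p(X)$. The permanence claims follow from (F1), (F2), and the stability of UMD under $X\mapsto\ell_p(X)$ and quotients.

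Now apply Lemma 3 to $\Sigma=i(S_X)$. Take $F_{ix}=f_v$, extended by zero on $N^*$, where $v\in S_{X^*}$ norms $x$. The hypotheses hold because $v(x')\le1-2\delta_X(\|x-x'\|)$ for $x'\in S_X$. ∎

## 5. Superreflexive amalgamation along a tree

A *tree* $T$ is a countable partially ordered set in which the predecessors of each node form a finite chain. A *segment* is a set $[t,u]=\{w:t\le w\le u\}$ with $t\le u$. Segments are *incomparable* if their least nodes are. In that case no node of one is comparable with a node of the other.

An *initial set* is a finite downward closed set. A difference of initial sets meets each segment in a segment or in the empty set. The *width* of a finite set is the number of its maximal nodes. Width is monotone and subadditive. A set of width $n$ meets at most $n$ members of any family of pairwise incomparable segments.

A *tree system* consists of finite-dimensional spaces $G_t$ ($t\in T$) and a norm on $G_I=\bigoplus_{t\in I}G_t$ for each segment $I$. We require that, for $I'\subset I$, the inclusion $G_{I'}\subset G_I$ is isometric and the coordinate projection is contractive. The duals $G_I^*$ form the *dual system*.

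Let $c_{00}$ be the space of finitely supported $z=(z_t)$ with $z_t\in G_t$. Write $\|z\|_I$ for the norm of $z|_I$, put $\|z\|_\infty=\sup_I\|z\|_I$, and let $\operatorname{wd}z$ be the width of the support of $z$. The system is *$p$-regular* if, with one constant, all $G_I$ are $p$-smoothable and
$$\|z\|_I\lesssim\Big(\sum_l\|z\|_{I_l}^p\Big)^{1/p}\tag{4}$$
for every partition of a segment $I$ into segments $I_l$.

**Theorem 4.** *For every tree system, $c_{00}$ has a completion $Z$ with an FDD such that:*

1. *$\|z\|_\infty\lesssim\|z\|_Z$, and $\|z\|_Z\lesssim\|z\|_I$ if $z$ is supported on a segment $I$.*
2. *If the system is $p$-regular, $Z$ is $r$-smoothable for all $1<r<p$.*
3. *If the dual system is $q'$-regular, $Z$ is $r$-convexifiable for all $r>q$.*

### 5.1. The norm

For $j\ge0$, let $a_j(z)$ be the maximum of $\min_l\|z\|_{I_l}$ over families of $2^j$ pairwise incomparable segments, or $0$ if there is no such family. Thus $a_0(z)=\|z\|_\infty$. Put
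$$A(z)=\Big(\sum_{j\ge0}2^ja_j(z)^2\Big)^{1/2}.$$
This is an outer $L^2$ quasi-norm in the spirit of [DT]. We use the same notation in the dual system.

**Lemma 5.**

* *(a) Every $z\in c_{00}$ is a finite sum $\sum_jz^j$ with $\operatorname{wd}z^j\le2^{j+1}$ and $\|z^j\|_\infty\le a_j(z)$.*
* *(b) $A(z)$ is equivalent, with absolute constants, to $\|z\|_Z:=\sup\{\langle z,w\rangle:A(w)\le1\}$, where $w$ ranges over the finitely supported vectors of the dual system.*

*Proof.* (a) Let $S_j$ be the set of nodes $t$ such that $\|z\|_I>a_j(z)$ for some segment $I$ with $\min I\ge t$. These initial sets increase, $S_0=\emptyset$, and eventually they contain the support of $z$. Each maximal node of $S_j$ is the least node of a segment with $\|z\|_I>a_j(z)$. So $S_j$ has width less than $2^j$. Take $z^j=z|_{S_{j+1}\setminus S_j}$.

(b) An initial set of width $n$ splits into $n$ segments. Hence
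$$|\langle z,w\rangle|\le\min(\operatorname{wd}z,\operatorname{wd}w)\,\|z\|_\infty\|w\|_\infty.$$
Decomposing both vectors by (a), we get
$$|\langle z,w\rangle|\le2\sum_{j,k}2^{-|j-k|/2}\,2^{j/2}a_j(z)\,2^{k/2}a_k(w)\lesssim A(z)A(w).$$

Conversely, for each $j$ with $a_j(z)>0$, choose $2^j$ incomparable segments $I$ with $\|z\|_I\ge a_j(z)$. Let $w^j$ be $a_j(z)$ times the sum of norming functionals of these vectors $z|_I$. Then $\operatorname{wd}w^j\le2^j$ and $\|w^j\|_\infty\le a_j(z)$. The vector $w=\sum_j w^j$ satisfies $\langle z,w\rangle\ge A(z)^2$.

Since $\sum_{j<k}w^j$ has width less than $2^k$, we have $a_k(w)\le\sum_{j\ge k}a_j(z)$. Young's inequality gives $A(w)\lesssim A(z)$. ∎

Let $Z$ be the completion of $c_{00}$ under $\|\cdot\|_Z$. Restriction to an initial set does not increase $A$. So $(G_t)$ is an FDD of $Z$ in any enumeration compatible with the order. Part 1 of Theorem 4 is immediate.

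### 5.2. Martingale estimates

Assume that the system is $p$-regular. We use the Baire sum norm
$$B(z)=\sup\Big\{\Big(\sum_l\|z\|_{I_l}^2\Big)^{1/2}:\ I_l\text{ pairwise incomparable segments}\Big\}.$$
It has three properties.

* **(B1)** $B(z)\le(\operatorname{wd}z)^{1/2}\|z\|_\infty$.
* **(B2)** On vectors supported on a union of pairwise incomparable segments $I_l$, the norm $B$ is that of $(\sum_lG_{I_l})_{\ell_2}$.
* **(B3)** If $S_0\subset S_1\subset\cdots$ are initial sets and $z_l$ is supported on $S_l\setminus S_{l-1}$, then $B(\sum_l z_l)\lesssim(\sum_l B(z_l)^p)^{1/p}$.

The first two hold because a segment meets at most one member of an incomparable family. The third follows from (4) and Minkowski's inequality, since $p\le2$.

Below, $\|\cdot\|_2$ is the $L_2$ norm of a scalar random variable, and $M=2^m$ with $m\ge1$.

**Lemma 6.** *Let $h_1,\dots,h_M$ be predictable with values in $c_{00}$ and $\operatorname{wd}h_k\le n$. Put $b_k=(n\,\mathbb E\|h_k\|_\infty^2)^{1/2}$. Then, with a constant independent of $n$ and $m$,*
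$$\Big\|B\Big(\sum_k\varepsilon_kh_k\Big)\Big\|_2\lesssim m^2\Big(\sum_kb_k^p\Big)^{1/p}.$$

*Proof. Step 1.* Let $\Delta\subset\{1,\dots,M\}$ be an interval. Let $D=S\setminus S'$, where $S'\subset S$ are initial sets determined by the signs preceding $\Delta$, and $S$ has width at most $nM$. We claim that
$$\Big\|B\Big(\sum_{k\in\Delta}\varepsilon_kh_k|_D\Big)\Big\|_2\lesssim m\Big(\sum_{k\in\Delta}b_k^p\Big)^{1/p}.\tag{5}$$

Let $\ell(t)$ be the number of maximal nodes $u$ of $S$ with $u\ge t$. Split $D$ into the sets
$$H_j=\{t\in D:2^j\le\ell(t)<2^{j+1}\}\quad(0\le j<3m),\qquad H_*=\{t\in D:\ell(t)\ge M^3\}.$$
Each is a difference of initial sets.

Two incomparable nodes of $H_j$ cannot lie above a node $t\in H_j$, since then $\ell(t)\ge2^{j+1}$. So $H_j$ is a union of pairwise incomparable segments. Condition on the signs preceding $\Delta$. By (B2) and (F2), inequality (1) applies to $\sum_{k\in\Delta}\varepsilon_kh_k|_{H_j}$ in the norm $B$. Integrating, and using Minkowski's inequality and (B1), we find that $H_j$ contributes at most $C(\sum_{k\in\Delta}b_k^p)^{1/p}$.

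The set $H_*$ has width at most $nM/M^3$. By (B1) and the triangle inequality, it contributes at most $M^{-1}\sum_{k\in\Delta}b_k\le\max_{k\in\Delta}b_k$. This proves (5).

*Step 2.* Let $S_k$ be the initial set generated by the supports of $h_1,\dots,h_k$, with $S_0=\emptyset$. It is determined by $\varepsilon_1,\dots,\varepsilon_{k-1}$ and has width at most $nM$. Put $D_k=S_k\setminus S_{k-1}$ and $D_\Delta=\bigcup_{k\in\Delta}D_k$.

For a dyadic interval $\Delta\subset\{1,\dots,M\}$, let $\Delta^-$ and $\Delta^+$ be its first and second halves. Every pair $j<k$ lies in exactly one set $\Delta^-\times\Delta^+$. So, as in the Rademacher–Menshov argument,
$$\sum_k\varepsilon_kh_k=\sum_k\varepsilon_kh_k|_{D_k}+\sum_{l=1}^m\ \sum_{|\Delta|=2^l}\ \sum_{k\in\Delta^+}\varepsilon_kh_k|_{D_{\Delta^-}} .$$
By (B3), (B1) and Minkowski's inequality, the first sum contributes at most $C(\sum_k b_k^p)^{1/p}$. For fixed $l$, apply (B3) to the sum over $\Delta$, then Minkowski's inequality, then (5). Each of the $m$ levels contributes at most $Cm(\sum_k b_k^p)^{1/p}$. ∎

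**Lemma 7.** *If $h_1,\dots,h_M$ are predictable with values in $c_{00}$ and $A(h_k)\le1$, then $z=\sum_k\varepsilon_kh_k$ satisfies $\|A(z)\|_2\lesssim m^3M^{1/p}$.*

*Proof.* Decompose $h_k=\sum_jh_k^j$ by Lemma 5(a), and put $z^j=\sum_k\varepsilon_kh_k^j$. The numbers $b_{k,j}=2^{(j+1)/2}\|a_j(h_k)\|_2$ satisfy $\sum_jb_{k,j}^2\le2$. Lemma 6 and Hölder's inequality give
$$\sum_j\|B(z^j)\|_2^2\lesssim m^4M^{2/p-1}\sum_{k,j}b_{k,j}^2\lesssim m^4M^{2/p}.\tag{6}$$

Fix $l\ge0$. The sum of the $z^j$ with $j<l-m-1$ has width less than $2^l$. So among any $2^{l+1}$ incomparable segments, at least $2^l$ miss its support. Therefore
$$2^{l/2}a_{l+1}(z)\le\sum_{l-m-1\le j\le l+2m}B(z^j)+\sum_{j>l+2m}2^{(l-j)/2}\,2^{j/2}\|z^j\|_\infty .$$
For $l=0$ the right side also bounds $a_0(z)$.

Take $\ell_2$ norms in $l$. The first term contributes at most $(3m+2)(\sum_jB(z^j)^2)^{1/2}$. In the second, the sequence $(2^{j/2}\|z^j\|_\infty)_j$ has $\ell_2$ norm at most $\sum_kA(h_k)\le M$. It is convolved with a kernel of $\ell_1$ norm at most $C/M$. Thus
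$$A(z)\lesssim1+m\Big(\sum_jB(z^j)^2\Big)^{1/2},$$
and (6) finishes the proof. ∎

The last ingredient is due to Pisier [Pi]. We include a proof of the form we need.

**Lemma 8.** *Let $1<r<s\le2$. Suppose that, in a normed space, $\mathbb E\|\sum_{k\le M}\varepsilon_kh_k\|\le CM^{1/s}$ for all $M$ and all predictable $h_k$ with $\|h_k\|\le1$. Then the space is $r$-smoothable.*

*Proof.* The bound also holds for longer sequences having at most $M$ nonzero terms on each sample path. To see this, draw the signs of the zero and the nonzero terms from two independent sequences, and condition on the first.

Suppose that $\sum\|h_k\|^r\le1$ everywhere. Sorting the terms according to $2^{-j-1}<\|h_k\|\le2^{-j}$ gives
$$\mathbb E\Big\|\sum\varepsilon_kh_k\Big\|\le C\sum_{j\ge0}2^{-j}2^{(j+1)r/s}=:C_1 .$$

For a general sequence, the terms of norm greater than $1$ contribute at most $\sum\|h_k\|^r$. Cut the others greedily into consecutive groups with $\sum\|h_k\|^r\le1$. The groups are predictable, and there are at most $1+2\sum\|h_k\|^r$ of them. Conditioning at the start of each group gives
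$$\mathbb E\Big\|\sum\varepsilon_kh_k\Big\|\le C_1+C_2\,\mathbb E\sum\|h_k\|^r.$$

Define
$$\Theta(x)=\sup\ \mathbb E\Big(\Big\|x+\sum\varepsilon_kh_k\Big\|-C_2\sum\|h_k\|^r\Big),$$
the supremum being over all finite predictable sequences. Then $\Theta$ is even, convex and $1$-Lipschitz, and $\|x\|\le\Theta(x)\le\|x\|+C_1$. Prefixing one step shows that
$$\Theta(x+h)+\Theta(x-h)\le2\Theta(x)+2C_2\|h\|^r.$$

Let $|\cdot|$ be the equivalent norm with unit ball $\{\Theta\le C_1+1\}$. Let $|x|=1$, and let $g$ be a subgradient of $\Theta$ at $x$. Then $\|g\|\le1$ and $g(x)\ge\Theta(x)-\Theta(0)\ge1$. For $h\in\ker g$ we get $\Theta(x+h)\le\Theta(x)+2C_2\|h\|^r$. By convexity and $\Theta(0)\le C_1$, this gives $|x+h|\le1+2C_2\|h\|^r$.

A general small $h$ equals $\lambda x+h'$ with $h'\in\ker g$ and $|\lambda|+\|h'\|\lesssim\|h\|$. By homogeneity, $|x\pm h|\le1\pm\lambda+C\|h\|^r$. So the modulus of smoothness has power type $r$. ∎

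**End of the proof of Theorem 4.** Lemmas 5(b) and 7 give the hypothesis of Lemma 8 for every $1<s<p$. This proves part 2.

Let $Z^\sharp$ be the space built from the dual system. By Lemma 5(b), applied to both systems, $Z$ embeds isomorphically into $(Z^\sharp)^*$. So part 3 follows from part 2 and (F1). ∎

## 6. The universal space

We need a standard blocking argument (compare [Pr, OS]), with uniform constants.

**Lemma 9.** *Every FDD of a $p$-smoothable space $Y$ has a blocking such that $\|\sum y_l\|\lesssim(\sum\|y_l\|^p)^{1/p}$ for all finite sequences of successive blocks.*

*Proof.* Work in a $p$-smooth norm with constant $K$. Let $g_x$ be the norming functional of $x\neq0$. Smoothness and convexity give
$$\|x+y\|^p\le\|x\|^p+p\|x\|^{p-1}g_x(y)+2K^p\|y\|^p.$$
The map $x\mapsto g_x$ is norm continuous on the sphere, and the FDD is shrinking by reflexivity. So there are $m_1<m_2<\cdots$ such that $|g_x(y)|\le2^{-k}\|y\|$ for $0\neq x\in P_{m_k}Y$ and $y\in\ker P_{m_{k+1}}$. Block at these indices.

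Suppose that consecutive nonzero blocks $y_l$ are separated by a whole summand. Put $L=\max_l\|y_1+\dots+y_l\|$ and $S=(\sum\|y_l\|^p)^{1/p}$. Summing the inequality gives
$$L^p\le pL^{p-1}S+(1+2K^p)S^p,$$
so $L\lesssim S$. In general, treat even and odd $l$ separately. ∎

### Proof of Theorem B

We may assume that $\mathcal C$ is a nonempty set of nonzero subspaces of $C[0,1]$. Its members can then be labelled injectively by infinite binary sequences. Fix $\beta>1$; for the last claim of part 3, take $\beta=r/q$.

**Step 1: uniform enlargements.** For $X\in\mathcal C$, take $Y_X,P_n,i,E_n,f_v$ from Proposition 1. By (F1) and (F2), $Y_X$ is $p$-smoothable and $Y_X^*$ is $q'$-smoothable, with uniform constants.

Apply Lemma 9 to $Y_X$ and then to $Y_X^*$. After this blocking, the FDD has an upper $p$-estimate and its dual has an upper $q'$-estimate, again uniformly. Properties (a)–(c) survive the relabelling because $(\tau_n)$ decreases.

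Identify the $n$th summand with $\mathbb R^{d_n(X)}$. Let $C_0\ge1$ bound all $\|f_v\|$. Primes denote objects attached to a second space $X'$.

**Step 2: the tree.** Choose successively finer countable partitions $\Pi_1,\Pi_2,\dots$ of $\mathcal C$ such that any $X,X'$ in the same cell of $\Pi_n$ satisfy the following.

* (i) The first $n$ digits of their labels agree, and $d_k(X)=d_k(X')$ for $k\le n$. The two norms on the common vector space $P_nY_X=P_nY_{X'}$ differ by a factor of at most $2$.
* (ii) For each $x'\in B_{X'}$ there is $x''\in B_X$ with $\|P_nix''-P_ni'x'\|_{Y_X}\le\tau_n/C_0$.
* (iii) For each $v\in B_{X^*}$ there is $v'\in B_{X'^*}$ with $|f_v-f'_{v'}|\le\tau_n$ on $P_ni'(B_{X'})$.

Condition (i) can be arranged because the norms on a finite-dimensional space form a separable metric space. For (ii) and (iii), use the separability, in the Hausdorff pseudometric, of the family of nonempty bounded subsets of a finite-dimensional space. Apply it to the sets $P_ni(B_X)$ and $\{f_v|_{P_nY_X}:v\in B_{X^*}\}$.

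Let $T$ be the disjoint union of the $\Pi_n$, ordered by level and reverse inclusion. Each $X$ determines a branch $(t_n(X))_{n\ge1}$, and distinct spaces determine distinct branches. For $t\in\Pi_n$, put $G_t=\mathbb R^{d_n(X)}$ with $X\in t$. On $\bigoplus_{u\le t}G_u$ define $\nu_t=\sup_{X\in t}\|\cdot\|_{Y_X}$. For a segment $I$, set
$$\|z\|_I=\max_{[t,u]\subset I}\nu_u(z|_{[t,u]}).$$
If $t\le u$, then $\nu_u\le\nu_t$ on the domain of $\nu_t$. It follows that these norms form a tree system.

If the branch of $X$ contains $I$, then (i) and (a) give $\|z\|_{Y_X}\le\|z\|_I\lesssim\|z\|_{Y_X}$ for $z\in G_I$. Since the interval projections are uniformly bounded, $G_I^*$ is likewise uniformly isomorphic to the corresponding subspace of $Y_X^*$. By Step 1, the system is $p$-regular and its dual is $q'$-regular.

Let $Z$ be given by Theorem 4. Placing vectors on the branch of $X$, and restricting to that branch, define uniformly bounded operators
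$$j_X:Y_X\to Z,\qquad\pi_X:Z\to Y_X,\qquad \pi_Xj_X=\mathrm{Id}.$$
If the branches of $X$ and $X'$ share exactly $n\ge0$ nodes, then $\pi_Xj_{X'}=P_n$, where $P_0=0$. Also $j_X=j_{X'}$ on $P_nY_X$.

The space $\ell_2(T;Z)$ has an FDD. By Lemma 2, some space $U=\ell_2(T;Z)\oplus_2N$ has a basis and embeds into $\ell_2(Z)$. Part 2 holds for $U$ by Theorem 4 and (F2). It remains to renorm $U$.

**Step 3: isometric copies.** We spread each vector over many copies with geometric weights, a device related to the one in [K1]. Put
$$\xi_X=\sum_{n\ge1}2^{-n/2}e_{t_n(X)}\in\ell_2(T),\qquad J_Xx=\xi_X\otimes j_Xix\in U .$$
Let $\Sigma=\bigcup_XJ_X(S_X)$. For $u=J_Xx\in\Sigma$, choose $v\in S_{X^*}$ with $v(x)=1$. Put $F_u=\xi_X\otimes\pi_X^*f_v$, extended by zero on $N$. Both $\Sigma$ and $(F_u)$ are bounded.

Let $u'=J_{X'}x'\in\Sigma$. If $X'=X$, then $F_u(u')=v(x')\le1$, with equality for $u'=u$. Otherwise the branches share exactly $n$ nodes, and
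$$F_u(u')=(1-2^{-n})\,f_v(P_ni'x').\tag{7}$$
For $n\ge1$, (ii) and (c) give $f_v(P_ni'x')\le1+3\tau_n\le1+2^{-n-1}$. Hence, for every $n\ge0$,
$$F_u(u')\le1-2^{-n-1}.\tag{8}$$
Lemma 3 now gives an equivalent norm on $U$ in which every $J_X$ is isometric. This proves part 1.

**Step 4: uniform convexity.** Under the hypothesis of part 3,
$$\rho(\eta)=\sup\{\|x-y\|:X\in\mathcal C,\ x,y\in B_X,\ \|x+y\|\ge2-2\eta\}$$
tends to $0$ with $\eta$. Let $u,u'$ be as in Step 3, with $\eta=1-F_u(u')<\frac12$. Put $\rho_*=\rho(C\eta^{1/\beta})$ for a sufficiently large constant $C$. We claim that
$$\|u-u'\|\lesssim\sqrt\eta+\rho_*.\tag{9}$$
This is clear if $X=X'$. Otherwise, (7) and (8) give $n\ge1$, $2^{-n}\le2\eta$, $\tau_n\le\eta$ and $f_v(P_ni'x')\ge1-\eta$.

The following observation applies to any member of $\mathcal C$, for this $n$.

> If $w\in B_{X^*}$, $y\in B_X$ and $f_w(P_niy)\ge1-2\eta$, then some $e\in B_{E_n}$ satisfies $w(e)\ge1-C\eta^{1/\beta}$ and $\|y-e\|\le\rho_*$.

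Indeed, put $g=i^*P_n^*f_w$. By (c),
$$1-2\eta\le g(y)\le\|g\|\le1+2\eta-c(1-\|w|_{E_n}\|)^\beta .$$
So $1-\|w|_{E_n}\|\lesssim\eta^{1/\beta}$. Let $e\in B_{E_n}$ norm $w|_{E_n}$. By (a) and (b), $g(e)=w(e)$. Then $\|y+e\|\ge g(y+e)/(1+2\eta)$, which proves the observation.

Take $x''$ from (ii), and apply the observation in $X$ to $(v,x'')$. The resulting $e$ is within $\rho_*$ of $x''$. It is also within $\rho_*$ of $x$, because $v(x)=1$. Since $P_nie=ie$,
$$\|ix-P_ni'x'\|_{Y_X}\le\|i(x-e)\|+\|P_ni(e-x'')\|+\tau_n\lesssim\rho_*+\eta .$$

Take $v'$ from (iii), and apply the observation in $X'$ to $(v',x')$. It shows that $x'$ is within $\rho_*$ of $E_n'$. By (a),
$$\|i'x'-P_ni'x'\|_{Y_{X'}}\lesssim\rho_* .$$

The maps $j_X$ and $j_{X'}$ agree at $P_ni'x'$, so $\|j_Xix-j_{X'}i'x'\|\lesssim\rho_*+\eta$. Finally, $\|\xi_X-\xi_{X'}\|^2=2^{1-n}\le4\eta$. This proves (9).

By (9), Lemma 3 gives a uniformly convex norm in which all $J_X$ are isometric. If $\delta_X(t)\ge ct^q$ for all $X\in\mathcal C$, then $\rho(\eta)\lesssim\eta^{1/q}$. With $\beta=r/q$, (9) yields $\|u-u'\|^r\lesssim1-F_u(u')$. This also holds for $\eta\ge\frac12$, since $\Sigma$ is bounded. Lemma 3 then gives an $r$-convex norm. ∎

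### Proof of Corollary C

The conditions are necessary. The modulus of convexity does not decrease on passing to a subspace, an $\ell_2$-sum of copies of a superreflexive space is superreflexive, and a superreflexive space has an equivalent uniformly convex norm.

Conversely, in cases 1 and 2 the $\ell_2$-sum of $\mathcal C$ is superreflexive. Applying (F3) to this sum gives exponents and a constant common to all members of $\mathcal C$, so Theorem B applies. Case 3 follows from case 1. ∎

## References

* [AD] S. A. Argyros, P. Dodos, *Genericity and amalgamation of classes of Banach spaces*, Adv. Math. 209 (2007).
* [BCL] K. Ball, E. Carlen, E. Lieb, *Sharp uniform convexity and smoothness inequalities for trace norms*, Invent. Math. 115 (1994).
* [Da] M. M. Day, *Some more uniformly convex spaces*, Bull. Amer. Math. Soc. 47 (1941).
* [Do] P. Dodos, *On classes of Banach spaces admitting "small" universal spaces*, Trans. Amer. Math. Soc. 361 (2009).
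* [DF] P. Dodos, V. Ferenczi, *Some strongly bounded classes of Banach spaces*, Fund. Math. 193 (2007).
* [DT] Y. Do, C. Thiele, *$L^p$ theory for outer measures and two themes of Lennart Carleson united*, Bull. Amer. Math. Soc. 52 (2015).
* [E] P. Enflo, *Banach spaces which can be given an equivalent uniformly convex norm*, Israel J. Math. 13 (1972).
* [F] T. Figiel, *On the moduli of convexity and smoothness*, Studia Math. 56 (1976).
* [K1] O. Kurka, *Amalgamations of classes of Banach spaces with a monotone basis*, arXiv:1504.06862.
* [K2] O. Kurka, *Zippin's embedding theorem and amalgamations of classes of Banach spaces*, arXiv:1507.03899.
* [OS] E. Odell, Th. Schlumprecht, *A universal reflexive space for the class of uniformly convex Banach spaces*, Math. Ann. 335 (2006).
* [Pe] A. Pełczyński, *Any separable Banach space with the bounded approximation property is a complemented subspace of a Banach space with a basis*, Studia Math. 40 (1971).
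* [Pi] G. Pisier, *Martingales with values in uniformly convex spaces*, Israel J. Math. 20 (1975).
* [Pr] S. Prus, *Finite-dimensional decompositions with $p$-estimates and universal Banach spaces*, Bull. Polish Acad. Sci. Math. 31 (1983).
* [S] Th. Schlumprecht, *On Zippin's embedding theorem of Banach spaces into Banach spaces with bases*, arXiv:1408.3311.
* [T] E. Tokarev, *A solution of one J. Bourgain's problem*, arXiv:math/0206010.
* [Z] M. Zippin, *Banach spaces with separable duals*, Trans. Amer. Math. Soc. 310 (1988).
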